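\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}

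\title[Prym fibrations and Hodge structures of K3 type]{Prym fibrations and Hodge structures of K3 type of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which Hodge structures are the whole transcendental cohomology of a smooth projective variety. A Hodge structure of K3 type is always a summand of the cohomology of an abelian variety, by Kuga and Satake, and its endomorphisms form a CM field or a totally real field, by Zarhin. It can be the transcendental lattice of a surface only if its rank is at most 21.

We prove that every integral Hodge structure of K3 type whose endomorphism field is a CM field is isomorphic to $H^2(X,\Z)/\NS(X)$ for a simply connected smooth projective threefold $X$. There is no restriction on the rank or on the field. The same holds for a totally real field, if the dimension over that field is at most 5. Every arithmetic ball quotient of the first type is, birationally, the base of a family of such threefolds with the tautological periods. So threefolds with $h^{2,0}=1$ have period images of arbitrarily large dimension. We also realize all simple rational Hodge structures of ball type of higher weight.
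\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is a refinement of the construction problem for Hodge numbers, in which one prescribes the Hodge structure itself. For a smooth complex projective variety $X$, let $T^l(X)$ be the smallest sub-Hodge structure of $H^l(X,\Q)$ whose complexification contains $H^{l,0}(X)$. We ask which Hodge structures are of the form $T^l(X)$.

Let $C_{(n)}$ be the curve $v^2=u^n+1$. Cynk and Hulek \cite{CH}, for $n=3,4$, and Schreieder \cite{S}, for $n=3^c$, considered a quotient $Y_{(n)}^{(l)}$ of $C_{(n)}^l$ on which a single small piece of the transcendental cohomology survives. The geometry of these quotients was described by Flapan \cite{F} and, for every $n$, by Garbagnati \cite{G}. If one replaces the curves by abelian varieties, in order to reach more Hodge structures, then in general unwanted holomorphic forms survive on the quotient.

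The basic case of the question is that of a Hodge structure $T$ {\it of K3 type}, i.e.\ simple, polarizable and effective of weight 2, with $h^{2,0}=1$. By \cite{KS}, $T$ is a summand of the $H^2$ of an abelian variety, in general with a very large complement. By \cite{Z}, $E=\End(T)$ is a totally real field or a CM field. In the CM case $T$ moves in a complex ball of dimension $\dim_ET-1$. The structures coming from K3 surfaces and from the known hyperk\"ahler manifolds have rank at most 23; see \cite{BGS} for the fields which occur. Particular balls were related to surfaces with $p_g=1$, often quotients of products of curves, in \cite{DK}, \cite{GP} and \cite{M2}. A ball of dimension 10 comes from cubic fourfolds, see \cite{ACT}, \cite{LS}. Very recently Engel obtained a ball of dimension 12 from Calabi--Yau threefolds \cite{JS}, and the same report lists geometric examples of K3 type of ranks 26 and 30.

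We treat all CM fields and all ranks at once, and we also work in higher weight. Two definitions are needed to state the result. A Hodge structure $T$ of weight $l\geq 2$ is {\it realized} by $X$ if $X$ is a simply connected smooth projective variety with
$$h^{i,0}(X)=0\ \mbox{ for }0<i<l\qquad\mbox{and}\qquad T^l(X)\simeq T.$$
If a number field $E$ acts on $T$, we write $T_{\C}=\bigoplus T_\sigma$ for the eigenspace decomposition, indexed by the embeddings $\sigma:E\ra\C$. An effective polarizable $T$ with $h^{l,0}=1$ is {\it of ball type} if a CM field $E$ acts on it in such a way that, denoting by $\sigma_0$ the character of $T^{l,0}$,
$$T_{\sigma_0}\subset T^{l,0}\oplus T^{l-1,1},\qquad T_\sigma\subset T^{p_\sigma,q_\sigma}\ \mbox{ for some }(p_\sigma,q_\sigma)\mbox{ if }\sigma\neq\sigma_0,\overline{\sigma}_0.$$
A structure of K3 type whose endomorphism field is a CM field is of ball type. So are the structures $T^l$ of the Cynk--Hulek varieties; other Calabi--Yau examples are in \cite{YZ}.

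Our results can be collected as follows.\\

{\bf Main Theorem }{\it
\begin{itemize}
\item Let $T$ be of K3 type and $E=\End(T)$. Assume that $E$ is a CM field, or that $E$ is totally real and $\dim_ET\leq 5$. Then for every lattice $\Lambda\subset T$ there is a simply connected smooth projective threefold $X$ with an isomorphism of integral Hodge structures
$$H^2(X,\Z)/\NS(X)\simeq\Lambda.$$
\item Every simple Hodge structure of ball type of weight $l\geq 2$ is realized by a variety of dimension $l+1$.
\item Let $M$ be an arithmetic ball quotient of the first type, of any dimension. Over a dense Zariski open subset of $M$ there is a smooth projective family of simply connected threefolds with $h^{2,0}=1$, whose variation of Hodge structure of weight 2 is the sum of the tautological one and of a variation of type $(1,1)$.
\end{itemize}}

\medskip

The dimension 3 cannot be lowered (Remark \ref{rem: surfaces}). The theorem does not cover totally real fields with $\dim_ET\geq 6$. Our varieties are much less explicit than those in the papers quoted above, and we do not claim a Torelli theorem for them.

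The proof has two steps. The first one replaces the quotient by a finite group with a construction which isolates a {\it nontrivial} isotypic component of the transcendental cohomology. The second one exhibits $T$ as such a component. Section \ref{sec: prel} contains the Hodge theory and the auxiliary abelian schemes which are used in both steps.

In Section \ref{sec: prym} we carry out the first step. We cover a variety with curves which are stable under the group and we take the relative Prym variety of this family. For K3 surfaces with an involution this is the construction of \cite{MT} and \cite{ASF}. We compute its holomorphic forms for any variety and any group, by means of the fiber powers of the family of curves.

In Section \ref{sec: threefolds} we consider weight 2. For a CM field we start from van Geemen's half twist \cite{vG2}, in the form given by Moonen \cite{M1}, which writes $T$ as a tensor product over $E$ of two structures of weight 1. We let both factors move in such a way that $T$ is the monodromy invariant part of their tensor product over $\Q$. The families which appear are non-rigid abelian schemes of the kind found by Faltings \cite{Fa} and classified by M.-H.~Saito \cite{Sai}. Brauer--Severi varieties then allow us to prescribe the lattice.

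In Section \ref{sec: higher} we extend the argument to weight $l>2$ and to families.

\section{Preliminaries: the structures $T^l$ and the variations $\LL$}\label{sec: prel}
In this section we extend $T^l$ to open varieties (Section \ref{subsec: T}) and we construct some variations of weight 1 with large monodromy (Section \ref{subsec: L}). Varieties are complex, irreducible and quasi-projective. Hodge structures are rational and polarizable, unless they are said to be integral. A {\it variation} is a polarizable variation of rational Hodge structure on a smooth variety, whose monodromy preserves a lattice. In weight 1 we always assume that the Hodge types are $(1,0)$ and $(0,1)$.

\subsection{The structures $T^l$}\label{subsec: T}
\begin{definition}
Let $N$ be a graded-polarizable mixed Hodge structure. We denote by $\tau_lN$ the sum of the simple sub-Hodge structures of $\mathrm{Gr}^W_lN$ with nonzero $(l,0)$-part. For a smooth variety $U$ we put $T^l(U):=\tau_lH^l(U,\Q)$.
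\end{definition}
The functor $\tau_l$ is exact, because polarizable Hodge structures are semisimple. A sub-Hodge structure of $\tau_lN$ with zero $(l,0)$-part is zero.

\begin{lemma}\label{lemma: birational}
Let $\overline{U}$ be a smooth projective compactification of $U$. Then the restriction $T^l(\overline{U})\ra T^l(U)$ is an isomorphism. Hence a rational map $U\dashrightarrow U'$ of smooth varieties induces a map $T^l(U')\ra T^l(U)$. This is an isomorphism for birational maps and for projections of vector bundles.
\end{lemma}
\proof The restriction $H^l(\overline{U},\Q)\ra \mathrm{Gr}^W_lH^l(U,\Q)$ is surjective, and its kernel is a sum of Gysin images from smooth projective varieties of smaller dimension, see \cite[3.2.17 and 8.2.8]{D}. These images have no $(l,0)$-part. So every dense open immersion of smooth varieties induces an isomorphism on $T^l$, and the other statements follow.\endproof

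We will use the following known facts.
\begin{itemize}
\item For a variation $\VV$ on $B$, the groups $H^i(B,\VV)$ carry graded-polarizable mixed Hodge structures, functorial in $\VV$, and $H^0(B,\VV)$ is a sub-Hodge structure of each fiber. For a smooth projective morphism $f:Z\ra B$ the Leray spectral sequence degenerates and is compatible with these structures, see \cite{D}, \cite{Sa}. So $T^i(Z)$ has a natural filtration with graded pieces
\begin{equation}\label{eq: Leray}\tau_iH^{i-j}(B,R^jf_*\Q),\qquad 0\leq j\leq i.\end{equation}
\item The functor $R^1f_*\Q$ is an anti-equivalence between projective abelian schemes over $B$ up to isogeny and variations of weight 1 on $B$, see \cite[4.4.3]{D}.
\end{itemize}

\subsection{The variations $\LL$}\label{subsec: L}
A polarized Hodge structure of weight 1 is a triple $(W,\psi,J)$, where $\psi$ is an alternating form on $W$ and $J$ is a complex structure on $W_\R$ which preserves $\psi$ and satisfies $\psi(x,Jx)>0$ for $x\neq 0$. The next lemma is the standard construction of Kuga fiber varieties.

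\begin{lemma}\label{lemma: Kuga}
Let $H\subset Sp(W,\psi)$ be a connected almost $\Q$-simple group. Assume that $H_\R$ is normalized by the circle $\{\cos t+J\sin t\}$ and does not commute with $J$. Then there is a variation of weight 1 on a smooth variety $S$, with fiber $(W,J)$ at a base point, whose monodromy group is Zariski dense in $H$. All its fibers are conjugate to $(W,J)$ under $H(\R)$.
\end{lemma}
\proof Conjugation by $J$ restricts to a nontrivial Cartan involution of $H_\R$, so $H(\R)$ is not compact. Its symmetric space is the orbit $D$ of $J$ under $H(\R)^0$ in the Siegel space. The complex structure of the Siegel space at $J$ is induced by the element $t=\pi/4$ of the circle, so $D$ is a complex submanifold. Let $\Gamma\subset H(\R)^0$ be a torsion free arithmetic subgroup. Then $S=\Gamma\backslash D$ is a smooth variety by \cite{BB}, and the tautological variation descends to it. Since $H$ is almost $\Q$-simple and $H(\R)$ is not compact, $\Gamma$ is Zariski dense in $H$ by \cite{B}.\endproof

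\begin{proposition}\label{prop: L}
Let $E$ be a CM field and let $\sigma_0$ be an embedding of $E$. There is a variation $\LL$ of weight 1 with an action of $E$, on a smooth variety $S$, whose fiber $L$ has the following properties:
\begin{itemize}
\item $L_{\sigma_0}$ is of type $(1,0)$;
\item the $L_\sigma$ are irreducible and pairwise non-isomorphic representations of $\pi_1(S)$.
\end{itemize}
If $[E:\Q]>2$, one can also prescribe $r=\dim_EL\geq 3$ and, for $\sigma\neq\sigma_0,\overline{\sigma}_0$, the dimensions $p_\sigma$ of $L_\sigma^{1,0}$ and $q_\sigma$ of $L_\sigma^{0,1}$, provided that they are positive, $p_\sigma+q_\sigma=r$ and $p_{\overline{\sigma}}=q_\sigma$. In this case the complex Zariski closure of the monodromy group is the product of the groups $SL(L_\sigma)$, one for each pair $\{\sigma,\overline{\sigma}\}$, and $L_{\overline{\sigma}}$ is dual to $L_\sigma$.
\end{proposition}
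\proof Let $[E:\Q]>2$ and let $F$ be the maximal totally real subfield. We take as $L$ a sum of $r$ structures of weight 1, each of dimension 1 over $E$, with CM types chosen to give the required Hodge numbers. It has a polarization which is the trace of a skew-Hermitian form over $E$. The circle is contained in the unitary group of this form, and $J$ is not a scalar on $L_\sigma$ if $\sigma\neq\sigma_0,\overline{\sigma}_0$. So Lemma \ref{lemma: Kuga} applies to $H=\mathrm{Res}_{F/\Q}SU(L)$. The $L_\sigma$ are pairwise non-isomorphic because the standard representation of $SL_r$ is not self-dual for $r\geq 3$.

Let $[E:\Q]=2$. We choose $n$ such that $E\subset L:=\Q(\zeta_n)$ and we declare $L_{\sigma_0}$ to be of type $(1,0)$. The finite group $K=\mu_n\rtimes\mathrm{Gal}(L/E)$ acts $E$-linearly on $L$. So it preserves the Hodge structure and, by averaging, a polarization. The commutant of $\mu_n$ in $\End_\Q(L)$ is $L$, hence the commutant of $K$ is $E$. This means that $L_{\sigma_0}$ and $L_{\overline{\sigma}_0}$ are irreducible and non-isomorphic. We take $S=U/K$, where $U$ is the open subset of a faithful complex representation on which $K$ acts freely. Then $\pi_1(S)$ surjects onto $K$, and this defines $\LL$.\endproof

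\section{The Prym fibration $\cP$}\label{sec: prym}
In this section $G$ is a finite group acting on a smooth variety $Y$, and $e\in\Q[G]$ is an idempotent. An element $g\in G$ acts on cohomology by $(g^{-1})^*$. We construct an abelian scheme over a rational base which carries the first nonzero structure $eT^l(Y)$, and we prove the following theorem.

\begin{theorem}\label{theorem: prym}
Let $l\geq 2$ and assume that $eT^i(Y)=0$ for $0\leq i<l$. Then there are a smooth projective variety $P$ and a rational map $a:Y\dashrightarrow P$ such that:
\begin{itemize}
\item $P$ is simply connected and $h^{i,0}(P)=0$ for $0<i<l$;
\item $a^*$ maps $T^l(P)$ isomorphically onto $eT^l(Y)$.
\end{itemize}
Moreover, $eT^l(Y)$ is realized by a variety of dimension $l+1$.
\end{theorem}

By Lemma \ref{lemma: birational} and equivariant resolution of singularities we can assume that $Y$ is projective. We also assume $d:=\dim Y\geq 2$, since otherwise $P$ can be a point.

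\subsection{The family of curves and its fiber powers}
Let $q:Y\ra Y/G\subset\PP^N$ be the quotient map followed by an embedding, and let $R$ be the space of forms of degree $l$ on $\PP^N$. For $b=(f_1,\ldots,f_{d-1})\in R^{d-1}$ we put
$$C_b:=\{q^*f_1=\ldots=q^*f_{d-1}=0\}\subset Y.$$
Let $B\subset R^{d-1}$ be the open subset where $C_b$ is a smooth curve. It is not empty, by Bertini's theorem, and the curves are connected because $q^*\cO(1)$ is ample. We obtain a smooth projective family $f:\cC\ra B$, on whose fibers $G$ acts.

Since $eT^0(Y)=0$, the idempotent $e$ annihilates the trivial representation, and hence $R^0f_*\Q$ and $R^2f_*\Q$. We put
$$\VV:=eR^1f_*\Q.$$

\begin{proposition}\label{prop: powers}
Let $1\leq j\leq i\leq l$. Then $\tau_iH^{i-j}(B,\VV^{\otimes j})=0$, unless $(i,j)=(l,1)$. Moreover, $\cC\ra Y$ has a rational section and induces an isomorphism
$$T^l(Y)\simeq T^l(\cC)=\tau_lH^{l-1}(B,R^1f_*\Q).$$
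\end{proposition}
\proof Let $\cC^j$ be the $j$-th fiber power of $\cC$ over $B$. It is smooth and connected, and the projection $\cC^j\ra Y^j$ is $G^j$-equivariant. Let $U\subset Y^j$ be the open set of the $j$-tuples with distinct images under $q$. Since $j\leq l$, any $j$ distinct points of $\PP^N$ impose independent conditions on $R$. Therefore
$$\{(y_1,\ldots,y_j,b)\in U\times R^{d-1}\ :\ y_1,\ldots,y_j\in C_b\}$$
is a vector bundle over $U$. The condition $b\in B$ defines a nonempty open subset of it, which is also open in $\cC^j$. So $\cC^j\ra Y^j$ has a rational section, and $T^i(Y^j)\simeq T^i(\cC^j)$ by Lemma \ref{lemma: birational}.

By the K\"unneth formula, $e^{\otimes j}\in\Q[G^j]$ annihilates all the direct images of $\Q$ under $\cC^j\ra B$ except the $j$-th one, from which it cuts out $\VV^{\otimes j}$. By \eqref{eq: Leray},
$$\tau_iH^{i-j}(B,\VV^{\otimes j})\simeq e^{\otimes j}T^i(Y^j).$$
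The $(i,0)$-part of the right hand side is
$$\bigoplus_{i_1+\ldots+i_j=i}eH^{i_1,0}(Y)\otimes\ldots\otimes eH^{i_j,0}(Y).$$
By the assumption this is zero for $i<jl$, which proves the vanishing.

The last equality of the statement follows from \eqref{eq: Leray}. Indeed $T^l(B)=0$ because $B$ is rational, and $H^{l-2}(B,R^2f_*\Q)=H^{l-2}(B,\Q)(-1)$ has no $(l,0)$-part.\endproof

\subsection{The holomorphic forms and the fundamental group}
Let $\pi:\cP\ra B$ be any projective abelian scheme with $R^1\pi_*\Q\simeq\VV$. It is an isogeny factor of the relative Jacobian $\mathcal{J}$ of $\cC$.

\begin{proposition}\label{prop: forms}
One has $T^i(\cP)=0$ for $0<i<l$. There is a rational map $a:Y\dashrightarrow\cP$ such that $a^*$ maps $T^l(\cP)$ isomorphically onto $eT^l(Y)$.
\end{proposition}
\proof The variation $R^j\pi_*\Q=\bigwedge^j\VV$ is a direct summand of $\VV^{\otimes j}$, and $T^i(B)=0$ for $i>0$. So \eqref{eq: Leray} and Proposition \ref{prop: powers} give the vanishing and the equality
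$$T^l(\cP)=\tau_lH^{l-1}(B,\VV).$$
Let $\delta>0$ be the degree of $q^*\cO(1)$ on $C_b$. We compose the morphism
$$\cC\ra\mathcal{J},\qquad x\mapsto \cO_{C_b}(\delta x)\otimes q^*\cO(-1),$$
with a homomorphism $\mathcal{J}\ra\cP$ which induces a nonzero multiple of the inclusion $\VV\subset R^1f_*\Q$. The composition is a morphism over $B$, and it also induces a nonzero multiple of this inclusion. So it maps $T^l(\cP)$ isomorphically onto $eT^l(\cC)$. We obtain $a$ by composing it with a rational section of $\cC\ra Y$.\endproof

\begin{proposition}\label{prop: pi1}
One can choose $\cP$ in its isogeny class so that it has a simply connected smooth projective compactification.
\end{proposition}
\proof Let $\overline{\cP}$ be a smooth projective compactification of $\cP$ and let $\Delta$ be the fundamental group of a fiber of $\pi$. The zero section gives $\pi_1(\cP)=\Delta\rtimes\pi_1(B)$, and this group surjects onto $\pi_1(\overline{\cP})$. The map $B\ra\overline{\cP}$ given by the zero section extends to a smooth projective compactification of $B$, which is rational and hence simply connected. So $\pi_1(B)$ has trivial image, and $\pi_1(\overline{\cP})$ is a quotient of the group of coinvariants of $\Delta$.

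The case $i=j=1$ of Proposition \ref{prop: powers} says that $H^0(B,\VV)=0$. Since the fiber of $\VV$ is $\Hom(\Delta,\Q)$, the group of coinvariants is finite. So the universal cover $P$ of $\overline{\cP}$ is smooth and projective. The preimage of $\cP$ in $P$ corresponds to a subgroup $\Delta'\rtimes\pi_1(B)$, with $\Delta'$ of finite index in $\Delta$. It is therefore an abelian scheme isogenous to $\cP$.\endproof

\subsection{The proof of Theorem \ref{theorem: prym}}
The variety $P$ of Proposition \ref{prop: pi1} and the map $a$ of Proposition \ref{prop: forms} have the required properties. Let $X\subset P\times\PP^{l+1}$ be a smooth complete intersection of very ample divisors, of dimension $l+1$. By the Lefschetz hyperplane theorem, $X$ is simply connected and has the same integral cohomology as $P\times\PP^{l+1}$ up to degree $l$. So $X$ realizes $eT^l(Y)$.\qed

\begin{remark}\label{rem: field}{\rm
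The assumption and the two displayed conclusions of Theorem \ref{theorem: prym} are algebraic: they concern regular differential forms and a finite fundamental group. If $Y$ and the action are defined over a subfield $k\subset\C$, then $P$, $a$ and $X$ can be defined over $k$. Indeed, one starts with the image $\cP$ of the endomorphism of $\mathcal{J}$ given by a multiple of $e$. It has a $k$-point on the zero section, so the pointed universal cover of $\overline{\cP}$ descends to $k$. So does the unique pointed lifting of the multiplication by $[\Delta:\Delta']$ on $\cP$. The remaining choices only require $k$ to be infinite.}
\end{remark}

\subsection{The invariant part of a tensor product}
We will use Theorem \ref{theorem: prym} through the following corollary.

\begin{corollary}\label{cor: invariants}
Let $\VV_1,\ldots,\VV_s$ be variations of weight 1 on a smooth variety $S$, and let $d_1,\ldots,d_s$ be positive integers with sum $l\geq 2$. Then
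$$\tau_lH^0\Big(S,{\textstyle\bigwedge^{d_1}}\VV_1\otimes\ldots\otimes{\textstyle\bigwedge^{d_s}}\VV_s\Big)$$
is realized by a variety of dimension $l+1$.
\end{corollary}
\proof Let $\mathcal{A}_i\ra S$ be an abelian scheme associated to $\VV_i$, and let $Y$ be the fiber product over $S$ of $d_i$ copies of $\mathcal{A}_i$, for $i=1,\ldots,s$. The group
$$G=\{\pm 1\}^l\rtimes(\mathfrak{S}_{d_1}\times\ldots\times\mathfrak{S}_{d_s})$$
acts on $Y$. Let $e$ be the projector of the character which is the product of the signs on $\{\pm1\}^l$ and is trivial on the permutations. A K\"unneth component of the cohomology of a fiber is annihilated by $e$, unless it has odd degree on each of the $l$ factors. So $e$ annihilates the cohomology of the fibers in degree less than $l$. In degree $l$ it cuts out $\bigotimes_i\bigwedge^{d_i}\VV_i$, because classes of degree 1 anticommute. Hence $eH^i(Y,\Q)=0$ for $i<l$, and $eH^l(Y,\Q)=H^0(S,\bigotimes_i\bigwedge^{d_i}\VV_i)$. We conclude by Theorem \ref{theorem: prym}.\endproof

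\section{The threefolds with $h^{2,0}=1$}\label{sec: threefolds}
In this section $T$ is of K3 type and $E=\End(T)$. For a smooth projective variety $X$ we put $\Lambda(X):=H^2(X,\Z)/\NS(X)$. We first realize $T$ over $\Q$, separately for CM fields and for totally real fields, and then we adjust the lattice. The result is the first part of the Main Theorem.

\begin{theorem}\label{theorem: threefolds}
Let $E$ be a CM field, or let $E$ be totally real and $\dim_ET\leq 5$. Then every lattice $\Lambda\subset T$ is isomorphic to $\Lambda(X)$ for a simply connected smooth projective threefold $X$.
\end{theorem}

\subsection{The case of a CM field}
\begin{proposition}\label{prop: CM}
If $E$ is a CM field, $T$ is realized by a threefold.
\end{proposition}
\proof The eigenspace $T_{\sigma_0}$ has types $(2,0)$ and $(1,1)$, and $T_\sigma$ has type $(1,1)$ for $\sigma\neq\sigma_0,\overline{\sigma}_0$. Let $\LL$ be as in Proposition \ref{prop: L} and put
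$$\MM:=\Hom_E(\LL,T).$$
It is a subvariation of $\LL^\vee\otimes T$, and its fiber $M$ has eigenspaces $M_\sigma=L_\sigma^\vee\otimes T_\sigma$. These only have the types $(1,0)$ and $(0,1)$. For $\sigma_0$ this holds because $L_{\sigma_0}$ has type $(1,0)$; for $\overline{\sigma}_0$ it follows by conjugation; for the other embeddings it holds because $T_\sigma$ has type $(1,1)$. So $\MM$ is a variation of weight 1.

Evaluation gives a morphism of Hodge structures $H^0(S,\LL\otimes_\Q\MM)\ra T$. By Schur's lemma,
$$H^0(S,\LL\otimes_\Q\MM)_\C=\bigoplus_{\sigma,\sigma'}\left(L_{\sigma'}\otimes L_\sigma^\vee\right)^{\pi_1(S)}\otimes T_\sigma=\bigoplus_\sigma \mathrm{id}_{L_\sigma}\otimes T_\sigma.$$
Evaluation sends $\mathrm{id}_{L_\sigma}\otimes t$ to $(\dim_EL)\,t$, so it is an isomorphism. We conclude by Corollary \ref{cor: invariants}.\endproof

\subsection{The case of a totally real field}
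Let $E$ be totally real and $m:=\dim_ET\leq 5$. In this subsection a subscript $\sigma$ denotes the extension of scalars along $\sigma:E\ra\R$, and $\sigma_0$ is the character of $T^{2,0}$. We use a variant over $E$ of the Kuga--Satake construction, cf.\ \cite{vG1}.

The elements of $E$ are self-adjoint for a polarization of $T$, see \cite{Z}. So the polarization is the trace of a quadratic form $Q$ over $E$. We choose its sign so that $Q$ is negative definite on the real plane $\Pi\subset T_{\sigma_0}$ underlying $T^{2,0}\oplus T^{0,2}$. We put
$$V:=T\oplus E(-1)^{5-m}$$
and we extend $Q$ by a sum of squares. Then $Q$ has signature $(3,2)$ at $\sigma_0$ and is positive definite at the other embeddings. Let $v_1,\ldots,v_5$ be an orthogonal basis of $V$, with $Q(v_1)$ and $Q(v_2)$ negative at $\sigma_0$.

Let $C$ be the even Clifford algebra of $V$, with the convention $v^2=Q(v)$. It is central simple of degree 4 over $E$. The even monomials $v_I$ form a basis, and those with $I\neq\emptyset$ have zero reduced trace. The anti-involution $*$ which reverses products has fixed space
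\begin{equation}\label{eq: sym}C^{\rm sym}=E\oplus zV,\qquad z:=v_1v_2v_3v_4v_5,\end{equation}
and $z$ commutes with $C$.

Let $w_1,w_2$ be an orthogonal basis of $\Pi$ with $Q(w_i)=-1$, and let $j:=w_1w_2\in C_{\sigma_0}$. Then $j^2=-1$ and $j^*j=1$. Conjugation by $\cos t+j\sin t$ rotates $\Pi$ by the angle $2t$ and fixes $\Pi^\perp$. We order $w_1,w_2$ so that this is the action of the circle which defines the Hodge structure on $V_{\sigma_0}$.

The element $u:=v_1v_2$ satisfies $u^*=-u$, and $u^2\in E$ is totally negative. For each $\sigma$ we put $u_\sigma:=u/\sqrt{-\sigma(u^2)}\in C_\sigma$. On $W:=C\oplus C$ we define the alternating form
$$\psi(x,y):=\tr_{E/\Q}\Trd(ux_1^*y_1+ux_2^*y_2),$$
and on $W_\R=\bigoplus W_\sigma$ the complex structure
$$Jx:=jx\ \mbox{ on }W_{\sigma_0},\qquad Jx:=-xu_\sigma\ \mbox{ on }W_\sigma\mbox{ if }\sigma\neq\sigma_0.$$

\begin{lemma}\label{lemma: polarization}
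Up to replacing $v_1$ by $-v_1$, $(W,\psi,J)$ is a polarized Hodge structure of weight 1.
\end{lemma}
\proof The map $J$ preserves $\psi$, because $j^*j=1$ and $u_\sigma uu_\sigma^*=u$. It suffices to check positivity on one copy of each $C_\sigma$. If $\sigma\neq\sigma_0$, then
$$\psi(x,Jx)=\sqrt{-\sigma(u^2)}\,\Trd(x^*x),$$
which is positive definite since $Q$ is positive definite at $\sigma$.

At $\sigma_0$ the connected spin group is transitive on the negative definite planes. So $gjg^{-1}=\pm u_{\sigma_0}$ for some $g$ with $g^*g=1$. Left multiplication by $g$ preserves $\psi$, so we are reduced to the form $\Trd(ux^*u_{\sigma_0}y)$. It is diagonal in the basis $v_I$. Moreover
$$uv_I^*u_{\sigma_0}v_I=(-1)^{|I\cap\{1,2\}|}\,uu_{\sigma_0}\prod_{i\in I}\sigma_0(Q(v_i))$$
is a negative real number for every $I$. Hence $\psi(x,Jx)$ is definite on $W_{\sigma_0}$. Replacing $v_1$ by $-v_1$ changes its sign.\endproof

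\begin{proposition}\label{prop: RM}
If $E$ is totally real and $\dim_ET\leq5$, $T$ is realized by a threefold.
\end{proposition}
\proof If $E=\Q$, an even lattice in $(T,-Q)$ embeds primitively in the K3 lattice. By the surjectivity of the period map, $T\simeq T^2(Z)$ for a projective K3 surface $Z$, see \cite[Chapters 6 and 14]{H}. We take $Z\times\PP^1$.

Let $E\neq\Q$. The endomorphisms of the left $C$-module $W$ are the right multiplications by the elements $g\in M_2(C)$. Such an element preserves $\psi$ if and only if $gg^\dagger=1$, where $g^\dagger:=u\,{}^tg^*u^{-1}$. The condition $g=g^\dagger$ means that $gu$ is skew-Hermitian for $*$. By \eqref{eq: sym}, it defines a space of dimension $2\cdot10+16=36$ over $E$. So $\dagger$ is an involution of orthogonal type on an algebra of degree 8.

The identity component $H$ of the group $\{gg^\dagger=1\}$ is thus the restriction of scalars of an $E$-form of $SO_8$. It is almost $\Q$-simple, and $H_\C=\prod_\sigma SO_8$ acts on
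$$W_\C=\bigoplus_\sigma\C^4\otimes\C^8$$
through the second factors. Hence the commutant of $H$ in $\End_\Q(W)$ is $C$, acting on the left.

On $W_{\sigma_0}$ the circle $\cos t+J\sin t$ commutes with $H$. On $W_\sigma$, $\sigma\neq\sigma_0$, it is a noncentral subgroup of the corresponding factor of $H_\R$. So Lemma \ref{lemma: Kuga} gives a variation $\WW$ on a variety $S$ with $H^0(S,\bigwedge^2\WW)=(\bigwedge^2W)^H$.

The form $\psi$ identifies $(\bigwedge^2W)(1)$ with the self-adjoint endomorphisms of $W$, and the adjoint of $c\in C$ is $c^*$. Therefore $(\bigwedge^2W)^H\simeq C^{\rm sym}(-1)$. The circle acts on $C_{\sigma_0}$ by conjugation by $\cos t+j\sin t$, and trivially on the other $C_\sigma$. By \eqref{eq: sym} and the choice of $j$,
$$H^0\big(S,{\textstyle\bigwedge^2}\WW\big)\simeq E(-1)\oplus V\simeq T\oplus E(-1)^{6-m}.$$
We conclude by Corollary \ref{cor: invariants}.\endproof

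\subsection{The integral structure}
We identify $T^2(X)$ with $H^2(X,\Q)/\NS(X)_\Q$, and hence with the image of $H^2(X,\Q)$ in $H^2(X,\cO)$. By the exponential sequence in the analytic topology,
\begin{equation}\label{eq: exp}\Lambda(X)=\ker\left(H^2(X,\cO)\ra H^2(X,\cO^*)\right).\end{equation}

\begin{lemma}\label{lemma: Brauer}
Let $X$ be a simply connected smooth projective variety and $\lambda\in T^2(X)$. There is a simply connected smooth projective variety $X'$ with $T^2(X')=T^2(X)$ and $\Lambda(X')=\Lambda(X)+\Z\lambda$.
\end{lemma}
\proof The image $\alpha$ of $\lambda$ in $H^2(X,\cO^*)$ is torsion, so it belongs to the cohomological Brauer group. By Gabber's theorem \cite{dJ}, it is the class of a Brauer--Severi variety $\rho:X'\ra X$. The variety $X'$ is smooth, projective and simply connected, and $\rho^*$ is an isomorphism on $T^2$ and on $H^2(\cO)$. One has $\rho_*\cO^*=\cO^*$ and $R^1\rho_*\cO^*=\Z$. The Leray spectral sequence gives an exact sequence
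$$\Z\ra H^2(X,\cO^*)\ra H^2(X',\cO^*),$$
in which a generator of $\Z$ is sent to $\alpha$. The statement follows from \eqref{eq: exp}.\endproof

\subsection{The proof of Theorem \ref{theorem: threefolds}}
By Propositions \ref{prop: CM} and \ref{prop: RM}, $T$ is realized by a threefold $X_0$. We multiply the isomorphism $T^2(X_0)\simeq T$ by a positive integer so that $\Lambda(X_0)\subset\Lambda$. The index is finite, so finitely many applications of Lemma \ref{lemma: Brauer} give a simply connected $X_1$, of dimension at least 3, with $\Lambda(X_1)=\Lambda$. Let $X\subset X_1$ be a smooth threefold which is a complete intersection of very ample divisors. It is simply connected, and $H^2(X_1,\Z)\ra H^2(X,\Z)$ is an isomorphism of Hodge structures. Hence $\Lambda(X)\simeq\Lambda$.\qed

\begin{remark}\label{rem: surfaces}{\rm
Threefolds cannot be replaced by surfaces. By Noether's formula, a minimal surface with $p_g=1$ has $b_2=22-8h^{1,0}-K^2\leq 22$, so its transcendental lattice has rank at most 21.}
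\end{remark}

\section{The weight $l>2$ and the families over ball quotients}\label{sec: higher}
In the previous section $T$ was the invariant part of a tensor product with two factors. For weight $l$ we use $l$ factors, which are tied together by a determinant if $[E:\Q]>2$. The auxiliary variations do not depend on the periods of $T$, and this gives the statement on families.

\begin{theorem}\label{theorem: weight l}
Let $T$ be a Hodge structure of ball type of weight $l\geq 2$. Then $\tau_lT$ is realized by a variety of dimension $l+1$. In particular $T$ is realized if it is simple.
\end{theorem}
\proof For $l=2$ this is the proof of Proposition \ref{prop: CM}, which does not use that $T$ is simple. So let $l\geq 3$.

{\bf If $[E:\Q]=2$}, let $\LL$ be as in Proposition \ref{prop: L}, and let $\LL_1,\ldots,\LL_{l-1}$ be its pull-backs under the projections of $S^{l-1}$. The $\sigma_0$-eigenspace of $\LL_1\otimes_E\ldots\otimes_E\LL_{l-1}$ has type $(l-1,0)$. So
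$$\MM:=\Hom_E(\LL_1\otimes_E\ldots\otimes_E\LL_{l-1},T)$$
is a variation of weight 1. By Schur's lemma, applied to each factor of $\pi_1(S)^{l-1}$, evaluation identifies $H^0(S^{l-1},\LL_1\otimes_\Q\ldots\otimes_\Q\LL_{l-1}\otimes_\Q\MM)$ with $T$. We conclude by Corollary \ref{cor: invariants}.

{\bf If $[E:\Q]>2$}, the integers $p_\sigma$ and $q_\sigma$ attached to $T$ are positive, because $h^{l,0}=1$. Let $\LL$ be the variation of Proposition \ref{prop: L} with $r=l$ and with these integers, and put
$$\MM:=\Hom_E\big({\textstyle\bigwedge_E^{l-1}}\LL,T\big),\qquad I:=H^0\big(S,{\textstyle\bigwedge_\Q^{l-1}}\LL\otimes_\Q\MM\big).$$
The space $\bigwedge^{l-1}L_\sigma$ has type $(l-1,0)$ for $\sigma=\sigma_0$. For $\sigma\neq\sigma_0,\overline{\sigma}_0$ it has types $(p_\sigma-1,q_\sigma)$ and $(p_\sigma,q_\sigma-1)$. So $\MM$ is a variation of weight 1, and
\begin{equation}\label{eq: M}M_\sigma\simeq L_\sigma\otimes(\det L_\sigma)^{\vee}\otimes T_\sigma.\end{equation}
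Evaluation maps $\bigwedge_\Q^{l-1}\LL\otimes\MM$ onto the constant variation $T$. Since the monodromy is semisimple, $I\ra T$ is surjective. By Corollary \ref{cor: invariants} it suffices to prove that $\dim I^{l,0}\leq1$, because then $\tau_lI\simeq\tau_lT$.

The space $I^{l,0}$ consists of the elements of $\bigwedge^{l-1}L^{1,0}\otimes M^{1,0}$ which are invariant under all the groups $SL(L_\sigma)$. For $\sigma\neq\sigma_0,\overline{\sigma}_0$, let $\xi\in\mathfrak{sl}(L_\sigma)$ act as $q_\sigma$ on $L_\sigma^{1,0}$ and as $-p_\sigma$ on $L_\sigma^{0,1}$. By duality and by \eqref{eq: M}, $\xi$ acts as $q_\sigma>0$ on $L_\sigma^{1,0}$ and $M_\sigma^{1,0}$, and as $p_\sigma>0$ on $L_{\overline{\sigma}}^{1,0}$ and $M_{\overline{\sigma}}^{1,0}$. It acts as zero on the other eigenspaces. So an element of $I^{l,0}$ does not involve the eigenspaces of $\sigma$ and $\overline{\sigma}$. As $L_{\overline{\sigma}_0}^{1,0}=0$, we obtain
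$$I^{l,0}\subset{\textstyle\bigwedge^{l-1}}L_{\sigma_0}\otimes\big(M_{\sigma_0}^{1,0}\oplus M_{\overline{\sigma}_0}\big).$$
As representations of $SL(L_{\sigma_0})$, the first factor is $L_{\sigma_0}^\vee$, the space $M_{\sigma_0}^{1,0}$ is one copy of $L_{\sigma_0}$, and $M_{\overline{\sigma}_0}$ is a sum of copies of $L_{\sigma_0}^\vee$. Since $l\geq 3$, there are no invariants in $L_{\sigma_0}^\vee\otimes L_{\sigma_0}^\vee$. So $\dim I^{l,0}\leq 1$.\endproof

\begin{theorem}\label{theorem: families}
Let $\TT$ be a variation of weight $l\geq2$ on a smooth variety $M$, with an action of a CM field for which all the fibers are of ball type. Assume that the very general fiber is simple. Then over a dense Zariski open subset $M'\subset M$ there is a smooth projective family $\varphi:\mathcal{X}\ra M'$ of simply connected $(l+1)$-folds such that
$$R^l\varphi_*\Q\simeq\TT|_{M'}\oplus\mathbb{N},\qquad\mbox{with }\mathbb{N}^{l,0}=0.$$
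\end{theorem}
\proof In the proofs of Proposition \ref{prop: CM} and Theorem \ref{theorem: weight l} we replace $T$ by $\TT$. We denote by $S'$ the base used there, which is $S$ or $S^{l-1}$. Then $\MM$ is a variation of weight 1 on $S'\times M$. So the varieties $Y$ in the proof of Corollary \ref{cor: invariants} form a family over $M$ with an action of $G$.

We apply Theorem \ref{theorem: prym} and Remark \ref{rem: field} to the generic fiber of this family, after choosing an embedding of fields $\C(M)\subset\C$. Then we spread out the result. Over a dense open subset $M'$ we obtain smooth projective families with fibers $\overline{Y}_t\supset Y_t$, $P_t$ and $X_t\subset P_t\times\PP^{l+1}$, where $X_t$ is a simply connected complete intersection. We also obtain a flat family of graphs of rational maps $a_t:\overline{Y}_t\dashrightarrow P_t$, such that $a_t^*$ identifies $H^{l,0}(P_t)$ with $eH^{l,0}(\overline{Y}_t)$.

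Fix a point $s\in S'$. We compose the action of the graph of $a_t$, the restriction to the fiber of $Y_t$ over $s$, the projector $e$ and the evaluation. This gives maps $H^l(P_t,\Q)\ra\TT_t$ which form a morphism of variations. By the proof of Theorem \ref{theorem: weight l}, it is an isomorphism on the $(l,0)$-parts. It is surjective because the very general $\TT_t$ is simple, and it splits by semisimplicity. Finally, $H^l(X_t,\Q)=H^l(P_t\times\PP^{l+1},\Q)$ is the sum of $H^l(P_t,\Q)$ and of K\"unneth components without $(l,0)$-part.\endproof

An {\it arithmetic ball quotient of the first type} is a variety $M=\Gamma\backslash\mathbb{B}^m$ obtained as follows. Let $E$ be a CM field, and let $(V,h)$ be a Hermitian space over $E$ which has signature $(1,m)$ at $\sigma_0$ and is definite at the embeddings different from $\sigma_0,\overline{\sigma}_0$. Then $\mathbb{B}^m$ is the set of positive lines in $V_{\sigma_0}$, and $\Gamma\subset U(V,h)$ is a torsion free arithmetic subgroup.

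The {\it tautological variation} $\TT$ on $M$ has fiber $V$. At the point $\ell\in\mathbb{B}^m$ one puts $V^{2,0}=\ell$ and $V^{0,2}=\overline{\ell}$, and $V^{1,1}$ is their orthogonal complement for $\tr_{E/\Q}h$. After rescaling $h$ by a suitable totally real element, we can assume that it is negative at all the definite places. Then $\tr_{E/\Q}h$ is a polarization, up to sign.

\begin{corollary}\label{cor: balls}
Over a dense Zariski open subset of $M$ there is a smooth projective family of simply connected threefolds with $h^{2,0}=1$, whose variation of weight 2 is the sum of $\TT$ and of a variation of type $(1,1)$. Its local period map is an immersion. In particular, period images of families of such threefolds have arbitrarily large dimension.
\end{corollary}
\proof The fibers of $\TT$ are of ball type. A very general line $\ell$ is not orthogonal to any nonzero vector of $V$. So the corresponding fiber has no Hodge classes, and it is simple because $h^{2,0}=1$. We apply Theorem \ref{theorem: families}. The period point of the threefold over $\ell$ is $\ell$ itself, and $m$ is arbitrary.\endproof

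Theorem \ref{theorem: threefolds}, Theorem \ref{theorem: weight l} and Corollary \ref{cor: balls} are the three parts of the Main Theorem.

\end{document}
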